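# Transportation onto mean-field Gibbs measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gibbs measures of $N$ weakly interacting diffusions on a torus are Lipschitz images of Gaussian measures, uniformly in $N$, exactly when the mean-field free energy satisfies a logarithmic Sobolev inequality. The interaction is any smooth pair potential, with no convexity or smallness assumption. We use this to settle the periodic case of a conjecture of Delgadino, Gvalani, Pavliotis and Smith. The $N$-particle log-Sobolev constants stay positive if and only if the mean-field constant is positive. They converge to it when computed over exchangeable laws, and they need not do so otherwise. The transport maps come from log-Hessian estimates along the Langevin flow, following Fathi, Mikulincer and Shenfeld.

## 1 Introduction

We ask when the equilibrium of a mean-field particle system is a Lipschitz image of a Gaussian measure, with a constant independent of the number of particles. Theorem 1 shows that a phase transition is the only obstruction. Theorems 2 and 3 compare the log-Sobolev constant of the particle system with that of its limit.

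Let $\mathbb T=\mathbb R^d/(2\pi\mathbb Z)^d$. Fix a smooth function $V$ on $\mathbb T$ and a smooth symmetric function $W$ on $\mathbb T^2$, and let $\sigma\propto e^{-V}dx$ be a probability measure. For signed measures we write $W(\xi,\xi')=\iint W\,d\xi\,d\xi'$ and $W\xi=\int W(\cdot,y)\,d\xi(y)$. With $\mu^x=\frac1N\sum_i\delta_{x_i}$, the Gibbs measure on $\mathbb T^N$ is
$$G_N(dx)\propto\exp\Big(-\tfrac N2W(\mu^x,\mu^x)\Big)\,\sigma^{\otimes N}(dx).$$
Let $H$ and $I$ denote relative entropy and relative Fisher information. The free energy and its dissipation are
$$F(\mu)=H(\mu|\sigma)+\tfrac12W(\mu,\mu),\qquad D(\mu)=I(\mu|\Gamma(\mu)),\qquad\text{where }\Gamma(\mu)\propto e^{-W\mu}\sigma .$$
The two log-Sobolev constants are
$$\lambda_N=\inf_\nu\frac{I(\nu|G_N)}{H(\nu|G_N)},\qquad\lambda_\infty=\inf_\mu\frac{D(\mu)}{F(\mu)-\min F}.$$
The infima run over smooth positive densities with nonzero denominator. We write $\lambda_N^{\rm ex}$ for the first infimum restricted to exchangeable $\nu$.

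Delgadino, Gvalani, Pavliotis and Smith [DGPS] proved that $\limsup\lambda_N\le\lambda_\infty$, and conjectured that the $N$-particle constants converge to $\lambda_\infty$. The conjecture predicts in particular a uniform log-Sobolev inequality throughout the regime $\lambda_\infty>0$. Such an inequality is the hypothesis of their results on uniform-in-time propagation of chaos.

Uniform inequalities were first obtained for convex potentials [Mal] and for weak interactions [GLWZ]. Wang [W24] and Chewi, Nitanda and Zhang [CNZ] treated energies that are convex along linear interpolations of measures, and Monmarché [Mon] allowed a limited failure of this convexity. The closest result we know is due to Bauerschmidt, Bodineau and Dagallier [BBD]. Using an auxiliary Gaussian field, as in [BB], they reach the critical temperature for certain models with quadratic interaction. For general interactions their criterion requires convexity of a projected free energy. Wang [W25] obtained estimates at large scales, with additive defects, throughout the subcritical regime. The finite-dimensional analogue of the conjecture is a theorem of Chewi and Stromme [CS].

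Our approach is through transport. Fathi, Mikulincer and Shenfeld [FMS] showed that the Langevin map of Kim and Milman [KM] is Lipschitz, independently of the dimension, for log-Lipschitz perturbations of a Gaussian; see [BP, Gw] for refinements. They write the Hessian of $\log P_tf$ as an expectation under a tilted law and control the tilt by a reverse Hölder inequality. Their theorem does not give a uniform bound here, since the log-density of $G_N$ has Lipschitz constant of order $\sqrt N$. We run their argument conditionally on finitely many modes of the interaction, and straighten those modes with the Morse lemma. The errors that remain are log-Lipschitz with bounded constants, so their theorem removes them. The same flow was used in [CNZ] in the convex case.

### Main results

**Lipschitz transport.** Let $\gamma_n$ be the standard Gaussian measure on $\mathbb R^n$. We give $\mathbb T^N$ the product Riemannian metric.

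**Theorem 1.** *The following are equivalent.*

1. *$\lambda_\infty>0$.*
2. *The equation $\mu=\Gamma(\mu)$ has a unique solution $\pi$, and $\int h^2d\pi+W(h\pi,h\pi)>0$ for every nonzero $h\in L^2(\pi)$ of mean zero.*
3. *There are $k$ and $L$ such that, for every $N$, the measure $G_N$ is the image of $\gamma_{dN+k}$ under an $L$-Lipschitz map.*
4. *$\inf_N\lambda_N>0$.*

**The limit of the constants.** Laws of indistinguishable particles are exchangeable. For these the conjecture holds with its exact constant.

**Theorem 2.** *For all $V$ and $W$, $\lim_{N\to\infty}\lambda_N^{\rm ex}=\lambda_\infty$.*

**Without exchangeability.** When all laws are admitted, the equality can fail.

**Theorem 3.** *Let $d=1$, $V=0$ and $W(x,y)=\cos(x-y)$. Then $\lambda_N\le2$ for every $N$, while $\lambda_\infty\ge2+\frac19$.*

The conjecture in [DGPS] also covers confined particles in $\mathbb R^d$. We do not treat that case.

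## 2 Preliminaries

Constants $C,c>0$ never depend on $N$. We use the Gaussian log-Sobolev inequality, tensorization, the Holley–Stroock lemma and Herbst's argument as in [BGL].

### The Langevin transport map

Let $P_tf(y)=\int f(e^{-t}y+\sqrt{1-e^{-2t}}\,z)\,d\gamma_n(z)$. We need the construction of [KM] with a parameter.

**Proposition 1.** *Let $B\subset\mathbb R^k$ be a closed ball and $f_\varphi=e^{-\mathcal H_\varphi}$, where $\mathcal H$ is smooth on $B\times\mathbb R^n$ and bounded with all its derivatives. Suppose that, in operator norm and for all $t>0$,*
$$\|\nabla^2\log P_tf_\varphi\|\le ae^{-t},\qquad\|\partial_\varphi\nabla\log P_tf_\varphi\|\le be^{-t}.$$
*Then there are maps $T_\varphi$ pushing $\gamma_n$ onto the normalization of $f_\varphi\gamma_n$, with*
$$|T_\varphi(y)-T_{\varphi'}(y')|\le e^a\big(|y-y'|+b|\varphi-\varphi'|\big).$$

*Proof.* The measures $(P_tf_\varphi)\gamma_n$ solve the continuity equation with velocity $v_t=-\nabla\log P_tf_\varphi$. Let $T_{\varphi,t}(y)$ be the position at time $0$ of the integral curve that passes through $y$ at time $t$. This map pushes $(P_tf_\varphi)\gamma_n$ onto $f_\varphi\gamma_n$, and it satisfies the stated bound by Grönwall's lemma. Since $|v_t|\le e^{-t}\|\nabla\mathcal H_\varphi\|_\infty$, it converges uniformly as $t\to\infty$. Finally, $P_tf_\varphi\to\int f_\varphi\,d\gamma_n$ boundedly. ∎

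By [FMS, Theorem 1], if $b$ is $\ell$-Lipschitz on $\mathbb R^n$, then the normalization of $e^{-b}\gamma_n$ is the image of $\gamma_n$ under a map with Lipschitz constant $e^{10(\ell+\ell^2)}$. Nonsmooth $b$ are covered by mollification and the Arzelà–Ascoli theorem. Applying this to $b\circ T$ gives the following.

**Lemma 1.** *Let $\mu=T_\#\gamma_n$, where $T$ is an $L$-Lipschitz map into a metric space, and let $b$ be $\ell$-Lipschitz on that space. Then the normalization of $e^{-b}\mu$ is the image of $\gamma_n$ under a map whose Lipschitz constant depends only on $L$ and $\ell$.*

### Splitting the interaction

For a signed measure $\xi$ on $\mathbb T$, set
$$\|\xi\|^2=\sum_{n\in\mathbb Z^d}(1+|n|^2)^{-d-1}|\hat\xi(n)|^2 .$$
This is a Hilbert norm, and $x\mapsto\delta_x$ is bounded and Lipschitz for it. Because $W$ is smooth,
$$|W(\xi,\xi')|\le A_0\|\xi\|\|\xi'\|,\qquad\|W\xi\|_{C^\ell}\le C_\ell\|\xi\|\quad(\ell\ge0).\tag{1}$$
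Separating low and high frequencies, write
$$A_0\|\xi\|^2=\Big|\int\psi\,d\xi\Big|^2+\Big|\int\vartheta\,d\xi\Big|^2 ,$$
where $\psi:\mathbb T\to\mathbb R^k$ is a trigonometric polynomial and $\vartheta:\mathbb T\to\ell^2$ satisfies $|\vartheta|\le\frac14$. Put
$$m(\xi)=\int\psi\,d\xi,\qquad\widetilde W(x,y)=W(x,y)+\langle\psi(x),\psi(y)\rangle .$$
Then $\widetilde W$ is almost positive definite:
$$\widetilde W(\xi,\xi)\ge-\Big|\int\vartheta\,d\xi\Big|^2\ge-\tfrac1{16}\|\xi\|_{TV}^2 .\tag{2}$$

## 3 Transport onto the Gibbs measure

Here we prove Theorem 1. As in [BBD], we introduce a field $\varphi\in\mathbb R^k$. Define a number $U_N(\varphi)$ and a probability measure $\nu_\varphi$ by
$$e^{-\frac N2|\varphi-m(\mu^x)|^2}G_N(dx)=e^{-U_N(\varphi)}\nu_\varphi(dx).\tag{3}$$
The mean-field counterpart of $U_N/N$ is
$$U(\varphi)=\inf_\mu F_\varphi(\mu),\qquad F_\varphi(\mu)=F(\mu)+\tfrac12|\varphi-m(\mu)|^2 .$$

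Let $\Phi:\mathbb R^d\to\mathbb T$ apply $2\pi$ times the Gaussian distribution function to each coordinate. It pushes $\gamma_d$ onto the uniform measure, and its derivatives are bounded. For $z\in(\mathbb R^d)^N$ we write $x_i=\Phi(z_i)$. Then $\nu_\varphi$ is the image under $z\mapsto x$ of the normalization of $f_\varphi\gamma_{dN}$, where
$$f_\varphi=e^{-\mathcal H_\varphi},\qquad\mathcal H_\varphi(z)=\sum_i\big(V(x_i)-\langle\varphi,\psi(x_i)\rangle\big)+\tfrac N2\widetilde W(\mu^x,\mu^x).$$

The proof rests on two propositions, one for the particles given the field and one for the field.

**Proposition 2.** *For every $R$ there is $C_R$ such that, for all $|\varphi|\le R$, $t>0$ and $N$,*
$$\|\nabla^2\log P_tf_\varphi\|\le C_Re^{-2t},\qquad\|\partial_\varphi\nabla\log P_tf_\varphi\|\le C_R\sqrt N\,e^{-t}.$$

**Proposition 3.** *The function $U$ is smooth, and $|\nabla U_N-N\nabla U|\le C\sqrt N$ on $\mathbb R^k$. Condition 1 of Theorem 1 implies condition 2. Under condition 2 there is a diffeomorphism $\Xi$ of $\mathbb R^k$ with*
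$$U(\Xi(w))=\min U+\tfrac12|w|^2 .$$

We first derive the theorem from these statements.

*Proof of Theorem 1.* The implication 1 ⇒ 2 is part of Proposition 3.

*2 ⇒ 3.* Choose a closed ball $B_0$ centered at the origin so that $K=\Xi(B_0)$ contains the centered ball of radius $\|\psi\|_\infty+\sqrt{2k}$. Consider the probability measure on $K\times\mathbb T^N$ proportional to $e^{-U_N(\varphi)}d\varphi\,\nu_\varphi(dx)$.

In the variable $\zeta$ defined by $\varphi=\Xi(\zeta/\sqrt N)$, its first marginal has density proportional to $e^{-|\zeta|^2/2-b(\zeta)}$ on $\sqrt NB_0$, where
$$b(\zeta)=(U_N-NU)\big(\Xi(\zeta/\sqrt N)\big)-\log\big|\det D\Xi(\zeta/\sqrt N)\big| .$$
By Proposition 3, $b$ is $C$-Lipschitz on this ball. By Caffarelli's theorem [Caf], the Gaussian measure conditioned on a convex set is a $1$-Lipschitz image of $\gamma_k$. Lemma 1 therefore yields a $(C/\sqrt N)$-Lipschitz map $\Psi:\mathbb R^k\to K$ that pushes $\gamma_k$ onto the first marginal.

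Apply Propositions 1 and 2 on a ball containing $K$. The resulting maps satisfy
$$|T_\varphi(y)-T_{\varphi'}(y')|\le C\big(|y-y'|+\sqrt N|\varphi-\varphi'|\big).$$
The factors $\sqrt N$ cancel, so $(\zeta,y)\mapsto\Phi^{\otimes N}(T_{\Psi(\zeta)}(y))$ is $C$-Lipschitz. It pushes $\gamma_{k+dN}$ onto the second marginal.

By (3), that marginal is proportional to $c_N(m(\mu^x))\,G_N(dx)$, where
$$c_N(m)=\gamma_k\{\zeta:m+\zeta/\sqrt N\in K\}.$$
Markov's inequality gives $c_N(m)\ge\frac12$ for $|m|\le\|\psi\|_\infty$. Also $|\nabla c_N|\le\sqrt N$, and $x\mapsto m(\mu^x)$ is $(C/\sqrt N)$-Lipschitz. Hence $\log c_N(m(\mu^x))$ is $C$-Lipschitz, and Lemma 1 removes this factor.

*3 ⇒ 4.* The Gaussian log-Sobolev inequality gives $\lambda_N\ge2/L^2$.

*4 ⇒ 1.* This is the argument of [DGPS]. For a smooth positive density $\mu$, Sanov's theorem and Varadhan's lemma give $H(\mu^{\otimes N}|G_N)/N\to F(\mu)-\min F$. The law of large numbers gives $I(\mu^{\otimes N}|G_N)/N\to D(\mu)$. Thus
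$$\limsup\lambda_N\le\limsup\lambda_N^{\rm ex}\le\lambda_\infty .\tag{4}$$
∎

### 3.1 Stochastic representation of the Hessian

Let $s=1-e^{-2t}$. Denote by $\mathbb E_{t,y}$ and $\operatorname{Cov}_{t,y}$ the expectation and covariance under the tilted law
$$\nu_{t,y}(dz)\propto f_\varphi(z)\,e^{-|z-e^{-t}y|^2/2s}\,dz .$$
We have $\partial_u\log P_tf_\varphi(y)=-e^{-t}\,\mathbb E_{t,y}[\partial_u\mathcal H_\varphi]$. Differentiating the tilt in $y$ gives Bismut's formula for the Ornstein–Uhlenbeck semigroup:
$$\partial_v\partial_u\log P_tf_\varphi=-\frac{e^{-2t}}{s}\operatorname{Cov}_{t,y}\big(\partial_u\mathcal H_\varphi,\langle v,z\rangle\big).\tag{5}$$
For $b\in\mathbb R^k$ let $g_b(z)=\sum_i\langle b,\psi(x_i)\rangle$. Differentiating in $\varphi$ along $b$ gives
$$\langle b,\partial_\varphi\rangle\,\partial_u\log P_tf_\varphi=e^{-t}\Big(\mathbb E_{t,y}[\partial_ug_b]-\operatorname{Cov}_{t,y}(\partial_u\mathcal H_\varphi,g_b)\Big).\tag{6}$$

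### 3.2 Estimates

The next lemma takes the place of the reverse Hölder inequality in [FMS]. Its constant does not depend on the one-particle measures, so it applies to all the tilts at once. A comparison of the tilts with product measures also underlies [CNZ].

**Lemma 2.** *Let $\kappa_1,\dots,\kappa_N$ be probability measures on $\mathbb R^d$, and let $\nu\propto e^{-\frac N2\widetilde W(\mu^x,\mu^x)}\bigotimes_i\kappa_i(dz_i)$. There are probability measures $q_i$ with*
$$q_i\propto e^{-(\widetilde W\bar q)\circ\Phi}\kappa_i,\qquad\bar q=\frac1N\sum_i\Phi_\#q_i .$$
*For any such family, $q=\bigotimes_iq_i$ satisfies $\|d\nu/dq\|_{L^2(q)}\le C$.*

*Proof.* Given $h\in C(\mathbb T)$, let $q_i\propto e^{-h\circ\Phi}\kappa_i$ and form $\widetilde W\bar q$. This defines a continuous map from $C(\mathbb T)$ into the compact convex set of functions whose supremum norm and Lipschitz constant are at most those of $\widetilde W$. Schauder's theorem provides a fixed point.

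Expanding the quadratic form around $\bar q$ gives
$$\frac{d\nu}{dq}=\frac{e^{-Q}}{\mathbb E_qe^{-Q}},\qquad Q=\tfrac N2\widetilde W(\mu^x-\bar q,\mu^x-\bar q).$$
By independence only diagonal terms contribute to $\mathbb E_qQ$, so $\mathbb E_qQ\le2\|\widetilde W\|_\infty$. Jensen's inequality then bounds the denominator from below.

By (2), $-2Q\le|S|^2$, where $S=N^{-1/2}\sum_i(\vartheta(x_i)-\mathbb E_q\vartheta(x_i))$. We have $\mathbb E_q|S|\le\frac14$, and changing one coordinate changes $|S|$ by at most $1/(2\sqrt N)$. McDiarmid's inequality gives $q(|S|\ge\frac14+r)\le e^{-8r^2}$. Hence $\mathbb E_qe^{-2Q}\le\mathbb E_qe^{|S|^2}\le2$. ∎

**Lemma 3.** *If $|\varphi|\le R$ and $g$ is $1$-Lipschitz, then $\operatorname{Var}_{\nu_{t,y}}(g)\le C_Rs$.*

*Proof.* The measure $\nu_{t,y}$ has the form in Lemma 2. Each $q_i$ is a Gaussian measure with covariance $s\,\mathrm{Id}$, multiplied by the exponential of a function bounded by $C_R$. By the Holley–Stroock lemma and tensorization, $q$ satisfies a log-Sobolev inequality with constant $C_Rs$. Herbst's argument gives $\|g-\mathbb E_qg\|_{L^4(q)}^2\le C_Rs$. Therefore
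$$\operatorname{Var}_{\nu_{t,y}}(g)\le\|g-\mathbb E_qg\|_{L^4(q)}^2\,\|d\nu_{t,y}/dq\|_{L^2(q)}\le C_Rs .\qquad∎$$

### 3.3 Proof of Proposition 2

The matrix $\nabla^2\mathcal H_\varphi$ has diagonal blocks of size at most $C_R$ and off-diagonal blocks of size at most $C/N$. Its operator norm is thus at most $C_R$, so $\partial_u\mathcal H_\varphi$ is $C_R$-Lipschitz when $|u|=1$. The function $g_b$ is $C\sqrt N$-Lipschitz when $|b|=1$. Now apply the Cauchy–Schwarz inequality and Lemma 3 in (5) and (6). ∎

### 3.4 Proof of Proposition 3

We need a finite-dimensional fact, which is known from [RB, CRB]. We include a proof.

**Lemma 4.** *Let $U:\mathbb R^k\to\mathbb R$ be smooth and tend to $+\infty$ at infinity. If $|\nabla U|^2\ge c\,(U-\min U)$, then $U$ has exactly one critical point, a nondegenerate minimum.*

*Proof.* Near a minimizer, the Morse lemma with parameters gives coordinates $(p,q)$ in which $U-\min U=|p|^2+g(q)$, with $g\ge0$, $g(0)=0$ and $\nabla^2g(0)=0$. The hypothesis yields $|\nabla g|^2\ge c'g$ near $0$.

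For any $\varepsilon>0$ we have $\|\nabla^2g\|\le\varepsilon$ near $0$. Taylor's formula and the inequality $g(q-\nabla g(q)/\varepsilon)\ge0$ then give $|\nabla g|^2\le2\varepsilon g$ near $0$. Taking $2\varepsilon<c'$ shows that $g$ vanishes near $0$.

The set of minimizers is therefore a compact submanifold without boundary, and $U$ is nondegenerate in the normal directions. There are no other critical points, so $\mathbb R^k$ deformation retracts onto this submanifold. A contractible compact manifold without boundary is a point, as its top homology modulo $2$ shows. ∎

*Step 1: the function $U$ is smooth.* The fixed point argument of Lemma 2 gives a solution of
$$\rho_\varphi\propto\exp\big(\langle\varphi,\psi\rangle-\widetilde W\rho_\varphi\big)\,\sigma .\tag{7}$$
For any solution, (2) and Pinsker's inequality give
$$F_\varphi(\mu)-F_\varphi(\rho_\varphi)=H(\mu|\rho_\varphi)+\tfrac12\widetilde W(\mu-\rho_\varphi,\mu-\rho_\varphi)\ge\tfrac{15}{16}H(\mu|\rho_\varphi).$$
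So the solution is unique, and it is the unique minimizer of $F_\varphi$.

View (7) as an equation for $\widetilde W\rho_\varphi\in C(\mathbb T)$. Its linearization is $h\mapsto h+\widetilde W\xi_h$, where $\xi_h=(h-\int h\,d\rho_\varphi)\rho_\varphi$. This is a compact perturbation of the identity. Pairing it with $\xi_h$ gives at least $\frac{15}{16}\operatorname{Var}_{\rho_\varphi}(h)$, so an element of the kernel is constant, and hence zero. By the implicit function theorem, $\rho_\varphi$ and $U$ are smooth in $\varphi$, and
$$\nabla U(\varphi)=\varphi-m(\rho_\varphi),\qquad\rho_\varphi\propto e^{\langle\nabla U(\varphi),\psi\rangle}\,\Gamma(\rho_\varphi).\tag{8}$$
From the definition, $U$ tends to $+\infty$ at infinity and $\min U=\min F$.

*Step 2: comparison with $U_N$.* By (3), $\nabla U_N=N(\varphi-\mathbb E_{\nu_\varphi}m(\mu^x))$. Apply Lemma 2 with all $\kappa_i$ proportional to $e^{(\langle\varphi,\psi\rangle-V)\circ\Phi}\gamma_d$. Then $\bar q$ solves (7), so $\|d\nu_\varphi/d\rho_\varphi^{\otimes N}\|_{L^2}\le C$. By Cauchy–Schwarz,
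$$|\mathbb E_{\nu_\varphi}m(\mu^x)-m(\rho_\varphi)|\le C/\sqrt N .$$
Together with (8), this is the gradient bound.

*Step 3: condition 1 implies condition 2.* By (8), $D(\rho_\varphi)\le C|\nabla U(\varphi)|^2$. Hence
$$U(\varphi)-\min U=F(\rho_\varphi)-\min F+\tfrac12|\nabla U(\varphi)|^2\le\Big(\frac C{\lambda_\infty}+\frac12\Big)|\nabla U(\varphi)|^2 .$$
By Lemma 4, $U$ has a single critical point $\varphi_0$, which is nondegenerate. Then $\pi=\rho_{\varphi_0}$ minimizes $F$ and satisfies $\pi=\Gamma(\pi)$. Any solution of $\mu=\Gamma(\mu)$ solves (7) with $\varphi=m(\mu)$. This $\varphi$ is critical by (8), so $\mu=\pi$.

Whenever $\pi=\Gamma(\pi)$, we have
$$F(\mu)-F(\pi)=H(\mu|\pi)+\tfrac12W(\mu-\pi,\mu-\pi).\tag{9}$$
Since $\pi$ minimizes $F$, the quadratic form in condition 2 is nonnegative. Suppose it vanishes at $h$. Then $h+W(h\pi)$ is constant, so $h$ is smooth. For $\mu_\varepsilon=(1+\varepsilon h)\pi$,
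$$U(m(\mu_\varepsilon))\le F(\mu_\varepsilon)=\min U+O(\varepsilon^3).$$
Nondegeneracy of $\varphi_0$ forces $m(h\pi)=0$. By (2), $0=\int h^2d\pi+\widetilde W(h\pi,h\pi)\ge\frac{15}{16}\int h^2d\pi$, so $h=0$.

*Step 4: Morse coordinates.* Assume condition 2. By (8), the only critical point of $U$ is $\varphi_0=m(\pi)$. If $h\pi$ is the derivative of $\rho_\varphi$ at $\varphi_0$ in a direction $b\ne0$, then (9) gives
$$\nabla^2U(\varphi_0)(b,b)=\int h^2d\pi+W(h\pi,h\pi)+|b-m(h\pi)|^2>0 .$$
The Morse lemma provides $\Xi$ near $0$. By a partition of unity, choose a vector field $Y$ with $YU=2(U-\min U)$ that equals $\Xi_*(w\cdot\nabla)$ near $\varphi_0$. It is complete, since $U$ is proper, and all its orbits tend to $\varphi_0$ in negative time. The rule $\Xi(e^tw)=\exp(tY)(\Xi(w))$ extends $\Xi$ to the required diffeomorphism. ∎

## 4 Exchangeable laws

We now prove Theorem 2. By (4) we may assume $\lambda:=\lambda_\infty>0$, so all the conditions of Theorem 1 hold. Entropies and norms of functions are taken with respect to $G_N$ unless stated otherwise, and $\mathcal E(u)=\int|\nabla u|^2dG_N$. We obtain the sharp constant in two complementary situations.

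**Proposition 4.** *For every $\delta>0$ there is $C_\delta$ such that, for $N$ large enough in terms of $\delta$ and all symmetric Lipschitz functions $u$,*
$$\operatorname{Ent}(u^2)\le\Big(\frac4\lambda+\delta\Big)\mathcal E(u)+C_\delta\|u\|_2^2 .$$

**Proposition 5.** *Let $g_N$ be symmetric Lipschitz functions with $\sup_N\|g_N\|_\infty<\infty$ and $\mathcal E(g_N)\to E<\infty$. Let $c_N,\varepsilon_N>0$ converge to finite limits, not both zero. Then, along a subsequence,*
$$\lim\varepsilon_N^{-2}\operatorname{Ent}\big((c_N+\varepsilon_Ng_N)^2\big)\le4E/\lambda .$$

A truncation combines the two.

*Proof of Theorem 2.* For $c\in[\frac12,2]$ put $\Lambda_c(u)=u^2\log(u^2/c^2)-u^2+c^2\ge0$. Then $\operatorname{Ent}(u^2)\le\int\Lambda_c(u)\,dG_N$, with equality when $c=\|u\|_2$. For $u,a\ge0$, $b=u-a$ and $\delta\in(0,1)$, we claim that
$$\Lambda_c(u)\le(1+\delta)\Lambda_c(a)+(1+\delta)\,b^2\log_+b^2+C_\delta\,b^2(1+\log_+a).\tag{10}$$
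Fix $M\ge1$ with $(1+1/M)^2\le1+\delta$. If $|b|\le M(1+a)$, then (10) follows because $\sqrt{\Lambda_c}$ is $C\sqrt{1+\log_+r}$-Lipschitz on $[0,r]$. Otherwise $b>1$ and $u\le(1+1/M)b$, so $\Lambda_c(u)\le(1+\delta)b^2\log b^2+Cb^2$.

Suppose that $\lambda_N^{\rm ex}<\lambda'<\lambda$ along a subsequence. We pass to further subsequences without comment. There are smooth symmetric $u_N>0$ with
$$\|u_N\|_2=1,\qquad\operatorname{Ent}(u_N^2)>\frac4{\lambda'}\,\varepsilon_N^2,\qquad\text{where }\varepsilon_N^2=\mathcal E(u_N).$$
By Proposition 4, $\varepsilon_N$ is bounded. Write $u_N=c_N+\varepsilon_Ng_N$, where $g_N$ has mean zero and $\mathcal E(g_N)=1$.

The uniform log-Sobolev inequality of Theorem 1 bounds $\int g_N^2(1+\log_+g_N^2)\,dG_N$. We may thus assume that $c_N$, $\varepsilon_N$ and the laws of $g_N$ converge. Since $1=c_N^2+\varepsilon_N^2\|g_N\|_2^2$, the limits of $c_N$ and $\varepsilon_N$ are not both zero. The limit law, say that of $g$, has $\mathbb E[g^2\log_+g^2]<\infty$ by Fatou's lemma. By uniform integrability of $g_N^2$,
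$$\omega(R):=\log R\cdot\limsup_N\int_{|g_N|>R}g_N^2\,dG_N\le\log R\cdot\mathbb E[g^2;|g|\ge R]\longrightarrow0\qquad(R\to\infty).$$

Let $g_N^R$ be the truncation of $g_N$ to $[-R,R]$. Set $t_N=g_N-g_N^R$ and $a_N=c_N+\varepsilon_Ng_N^R>0$. Then $\mathcal E(g_N^R)+\mathcal E(t_N)=1$. For large $R$ we have $\|a_N\|_2\in[\frac12,2]$ and $\|t_N\|_2\le1$, and the latter gives
$$\int t_N^2\log_+t_N^2\,dG_N\le\operatorname{Ent}(t_N^2)+G_N(|g_N|>R).$$
Integrate (10) with $u=u_N$, $a=a_N$ and $c=\|a_N\|_2$, and divide by $\varepsilon_N^2$. We obtain
$$\frac4{\lambda'}\le(1+\delta)\Big(\varepsilon_N^{-2}\operatorname{Ent}(a_N^2)+\operatorname{Ent}(t_N^2)\Big)+C_\delta\log R\int_{|g_N|>R}g_N^2\,dG_N .$$
Apply Proposition 5 to $g_N^R$ and Proposition 4 to $t_N$. This gives
$$\frac4{\lambda'}\le(1+\delta)\Big(\frac4\lambda+\delta\Big)+C_\delta\,\omega(R).$$
Letting $R\to\infty$ and then $\delta\to0$ yields a contradiction. ∎

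### 4.1 Estimates

Let $\eta=\sqrt N(\mu^x-\pi)$. Since $\pi=\Gamma(\pi)$,
$$G_N=Z_N^{-1}e^{-Q}\pi^{\otimes N},\qquad Q=\tfrac12W(\eta,\eta),$$
and (1) gives $|Q|+|\nabla Q|^2\le C\|\eta\|^2$.

**Lemma 5.** *We have $c\le Z_N\le C$ and $\int e^{c\|\eta\|^2}dG_N\le C$.*

*Proof.* Under $\pi^{\otimes N}$ we have $\mathbb E\|\eta\|^2\le C$, so $Z_N\ge c$ by Jensen's inequality. By Theorem 1,
$$\int Q\,d\pi^{\otimes N}+\log Z_N=H(\pi^{\otimes N}|G_N)\le C\int|\nabla Q|^2d\pi^{\otimes N}\le C .$$
Hence $Z_N\le C$, and so $G_N(\|\eta\|\le C)\ge c$. The function $x\mapsto\|\eta\|$ is $C$-Lipschitz, and Herbst's argument finishes the proof. ∎

### 4.2 Proof of Proposition 4

We replace the empirical measure by a conditional law, a device used in [CRW, W25]. Let $\nu$ be an exchangeable smooth positive density, and let $\mathbb E$ denote expectation under $\nu$. Write $H=H(\nu|G_N)$, $I=I(\nu|G_N)$ and $S=1+I$. Theorem 1, Lemma 5 and the entropy inequality give
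$$H\le CS,\qquad\mathbb E\|\eta\|^2\le CS,\qquad I(\nu|\pi^{\otimes N})\le2I+2\mathbb E|\nabla Q|^2\le CS .$$
Fix $\delta\le\frac14$ and $N\ge1/\delta$. Set $r=\lceil\delta N\rceil$ and $j=N-r+1$. Let $\mu_i$ be the conditional law of $x_i$ given $x_1,\dots,x_{i-1}$.

*The conditional law is close to $\mu^x$.* Let $\mu'$ and $\mu''$ be the empirical measures of the first $j-1$ particles and of the last $r$ particles. Given $\mu^x$, each comes from a sample without replacement of size at least $r$. Therefore
$$\mathbb E\|\mu'-\mu^x\|^2+\mathbb E\|\mu''-\mu^x\|^2\le C/r .$$
By exchangeability, $\mu_j-\mu'=\mathbb E[\mu''-\mu'\mid x_1,\dots,x_{j-1}]$. Jensen's inequality gives
$$N\,\mathbb E\|\mu_j-\mu^x\|^2\le C/\delta .\tag{11}$$

*The entropy.* The numbers $a_i=\mathbb EH(\mu_i|\pi)$ sum to $H(\nu|\pi^{\otimes N})$. They are nondecreasing, by exchangeability and convexity. The log-Sobolev inequality for $\pi$ gives $a_N\le CI(\nu|\pi^{\otimes N})/N$. Thus
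$$H(\nu|\pi^{\otimes N})\le Na_j+ra_N\le Na_j+C\delta S .$$
By (1) and (11),
$$\mathbb EQ\le\tfrac N2\,\mathbb EW(\mu_j-\pi,\mu_j-\pi)+C\sqrt{S/\delta}+C/\delta .$$
Since $H=H(\nu|\pi^{\otimes N})+\mathbb EQ+\log Z_N$, identity (9) yields
$$H\le N\,\mathbb E[F(\mu_j)-\min F]+C\delta S+C\delta^{-2}.\tag{12}$$

*The Fisher information.* Identifying measures with their Lebesgue densities, exchangeability gives
$$I=N\,\mathbb E\big|\nabla_j\log\nu+\nabla V(x_j)+\nabla W\mu^x(x_j)\big|^2 .$$
Replace $\mu^x$ by $\mu_j$ using (1) and (11), and then condition on $x_1,\dots,x_j$. The conditional expectation of $\nabla_j\log\nu$ is $\nabla\log\mu_j(x_j)$. Hence
$$\big(N\,\mathbb ED(\mu_j)\big)^{1/2}\le I^{1/2}+C\delta^{-1/2}.\tag{13}$$

Combining (12) and (13) with $F-\min F\le D/\lambda$ gives $H\le(1/\lambda+C\delta)I+C\delta^{-2}$. After renaming $\delta$, this is the claim for smooth positive $u$. The general case follows by approximation. ∎

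### 4.3 Proof of Proposition 5

*Step 1: the linearized problem.* Write $\eta(f)=\int f\,d\eta$. Let $L=\Delta+\nabla\log\pi\cdot\nabla$, acting on the space $L^2_0(\pi)$ of functions of mean zero. On this space define
$$Ah=h+W(h\pi)-\int W(h\pi)\,d\pi .$$
The operator $A$ is a compact perturbation of the identity, and it is positive and invertible by condition 2. So $-AL$ is self-adjoint for the product $\langle f,A^{-1}g\rangle_\pi$ and has compact resolvent. Choose an orthonormal basis of eigenfunctions $e_a$, with eigenvalues $0<\omega_1\le\omega_2\le\cdots$. They are smooth by elliptic regularity, and
$$\int\nabla e_a\cdot\nabla e_b\,d\pi=\omega_a\delta_{ab}.$$
Testing the definition of $\lambda$ on $(1+\varepsilon A^{-1}e_1)\pi$ and letting $\varepsilon\to0$ gives $\lambda\le2\omega_1$.

Under $\pi^{\otimes N}$, the central limit theorem in Hilbert space shows that $\eta$ converges in law, for the norm $\|\cdot\|$, to white noise on $L_0^2(\pi)$. By Lemma 5, the weights $e^{-Q}$ are uniformly integrable. Under $G_N$, therefore, $\eta$ converges to the centered Gaussian field $\eta_\infty$ with covariance $A^{-1}$. The variables $\xi_a=\eta_\infty(e_a)$ are independent standard Gaussians, and they generate $\eta_\infty$.

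*Step 2: compactness.* Along a subsequence, $(g_N,\eta)$ converges in law under $\pi^{\otimes N}$, and hence also under $G_N$. The two limit laws are equivalent. Call the limiting pair $(g,\eta_\infty)$. We claim that $g$ is a function of $\eta_\infty$. In this step we work under $\pi^{\otimes N}$ and its limit.

Put $\chi_R(\eta)=\min(1,(R-\|\eta\|)_+)$ and $w_N=g_N\chi_R(\eta)$. On the support of $\chi_R$ we have $d\pi^{\otimes N}/dG_N\le C_R$, so $\int|\nabla w_N|^2d\pi^{\otimes N}\le C_R$.

Let $(f_b)$ be an orthonormal eigenbasis of $L$ in $L^2_0(\pi)$. The symmetric eigenfunctions of $-\sum_iL_i$ with eigenvalue at most $\Lambda$ are spanned by finitely many statistics
$$N^{-p/2}\sum_{i_1,\dots,i_p\ \rm distinct}f_{b_1}(x_{i_1})\cdots f_{b_p}(x_{i_p}).$$
Their number does not depend on $N$ once $N$ is large. Each differs by $o(1)$ in $L^2$ from a product of Hermite polynomials in the variables $\eta(f_b)$. This is the classical limit theorem for degenerate $U$-statistics [DM].

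It follows that $w_N$ lies within squared distance $C_R/\Lambda+o(1)$ of a polynomial in finitely many $\eta(f_b)$, with bounded degree and coefficients. In the limit, $g\chi_R(\eta_\infty)$ lies within squared distance $C_R/\Lambda$ of a function of $\eta_\infty$. Letting $\Lambda\to\infty$ and then $R\to\infty$ proves the claim.

*Step 3: the energy.* We return to $G_N$, whose generator is
$$\mathcal L_N=\sum_i\big(L_i-\nabla W(\mu^x-\pi)(x_i)\cdot\nabla_i\big).$$
Direct computation and (1) give
$$\mathcal L_N\eta(e_a)=-\omega_a\eta(e_a)+O\big(\|\eta\|^2/\sqrt N\big),\qquad\nabla\eta(e_a)\cdot\nabla\eta(e_b)=\omega_a\delta_{ab}+O\big(\|\eta\|/\sqrt N\big).$$
Let $(h_\alpha)$ be the orthonormal multivariate Hermite polynomials. Write $h_\alpha^N$ for $h_\alpha$ evaluated at $(\eta(e_a))_a$, and put $\omega_\alpha=\sum_a\alpha_a\omega_a$. By the chain rule and Lemma 5, $\mathcal L_Nh_\alpha^N+\omega_\alpha h_\alpha^N\to0$ in $L^2(G_N)$.

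By Step 2 we may expand $g=\sum_\alpha\beta_\alpha h_\alpha(\xi)$. For a finite sum $p_N=\sum\beta_\alpha h_\alpha^N$, both $\int\nabla g_N\cdot\nabla p_N\,dG_N$ and $\mathcal E(p_N)$ converge to the corresponding partial sum of $\sum\omega_\alpha\beta_\alpha^2$. By Cauchy–Schwarz, $\sum_\alpha\omega_\alpha\beta_\alpha^2\le E$.

The Gaussian log-Sobolev inequality now gives, for all real $c$ and $\varepsilon$,
$$\operatorname{Ent}\big((c+\varepsilon g)^2\big)\le2\varepsilon^2\sum_\alpha|\alpha|\beta_\alpha^2\le\frac{2\varepsilon^2}{\omega_1}E\le\frac{4\varepsilon^2}\lambda E .$$
In the same way, $2\operatorname{Var}(g)\le4E/\lambda$. If $\lim\varepsilon_N>0$, the first bound proves the proposition. If $\lim\varepsilon_N=0$, then $\varepsilon_N^{-2}\operatorname{Ent}((c_N+\varepsilon_Ng_N)^2)\to2\operatorname{Var}(g)$ by Taylor's formula, and the second bound applies. ∎

## 5 The circle

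*Proof of Theorem 3.* By rotation invariance, $x_1$ is uniform under $G_N$. Testing on $(1+\varepsilon\cos x_1)G_N$ and letting $\varepsilon\to0$ gives $\lambda_N\le2$.

For the mean-field constant, let $\mu=u^2\sigma$ with $u>0$. Write $H=H(\mu|\sigma)$, $I=I(\mu|\sigma)$ and $z=\int e^{ix}d\mu$. Then $F(\mu)=H+\frac12|z|^2$ and $\min F=0$. Since $(W\mu)''=-W\mu$, an integration by parts gives $D(\mu)\ge I+2|z|^2$.

Let $u_n$ be the Fourier coefficients of $u$, and put $B=\sum_{|n|\ge2}n^2|u_n|^2$. We have $I=4\sum n^2|u_n|^2$, and Weissler's inequality [Wei] states that $H\le2\sum|n||u_n|^2$. Hence
$$I-2H\ge2B,\qquad H\le4|u_1|^2+B .$$

We next show that $|u_1|\le|z|+\sqrt B$. This is clear if $B>1$. If $B\le1$, then $|u_1|\le u_0$ gives $1\le3u_0^2+B/4$, so $u_0\ge\frac12$. Moreover $\bar z=\sum_nu_nu_{1-n}$, and the terms with $n\notin\{0,1\}$ contribute at most $\sqrt B$ in absolute value. So $|u_1|\le2u_0|u_1|\le|z|+\sqrt B$.

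It follows that $F(\mu)\le9(|z|^2+B)$, and therefore
$$D(\mu)-2F(\mu)\ge|z|^2+2B\ge\tfrac19F(\mu).\qquad∎$$

## 6 Applications

Theorem 1 gives more than the log-Sobolev inequality predicted in [DGPS], because Lipschitz maps also transfer isoperimetry. Let $\mathcal I$ be the Gaussian isoperimetric profile, and let $G_N^+$ denote Minkowski content.

**Corollary 1.** *If $\lambda_\infty>0$, there is $c>0$ such that $G_N^+(E)\ge c\,\mathcal I(G_N(E))$ for all $N$ and all Borel sets $E\subset\mathbb T^N$.*

*Proof.* Let $T$ be the map in Theorem 1. The preimage of the $r$-neighborhood of $E$ contains the $(r/L)$-neighborhood of $T^{-1}(E)$. Apply the Gaussian isoperimetric inequality. ∎

Now let $\nu_t$ be the law of the particle system
$$dX_t^i=-\nabla V(X_t^i)\,dt-\frac1N\sum_j\nabla_1W(X_t^i,X_t^j)\,dt+\sqrt2\,dB_t^i .$$
This evolution preserves exchangeability, and $\frac d{dt}H(\nu_t|G_N)=-I(\nu_t|G_N)$. Theorems 1 and 2 thus give the following.

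**Corollary 2.** *If $\lambda_\infty>0$, then $H(\nu_t|G_N)\le e^{-ct}H(\nu_0|G_N)$ for all $N$, $t$ and $\nu_0$, with $c>0$ independent of $N$. For exchangeable $\nu_0$ one may take $c=\lambda_\infty-o(1)$ as $N\to\infty$.*

Two questions are left open. The first is to identify the limit of $\lambda_N$ over all laws. The second is the extension to $\mathbb R^d$, where the splitting of Section 2 would have to account for the tails.
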